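\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Corollary}[Thm]{Corollary}
\newtheorem{Proposition}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\title[A bound for the medial structure]{A nearly quadratic bound for the medial structure of regions in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Blum medial axis of a region in $\R^3$ is assembled from sheets, $Y$--branch curves and $6$--junction points. We ask how many junction points there can be when the boundary consists of $n$ simple patches. For polyhedra the answer has been known to lie between $n^2$ and $n^{3+\eps}$.

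We prove that the medial axis of a polyhedron with $n$ triangles and $L$--bit integer coordinates has $O(n^{2+\eps}L^{C})$ vertices, for every $\eps>0$ and some $C=C(\eps)$. The exponent $2$ is optimal.

The same bound holds for regions bounded by $n$ semialgebraic patches of bounded degree, if we count the junction points whose balls can be enlarged by a fixed factor, at each contact, without cutting the patch touched there. For convex patches this is no restriction.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Omega\subset\R^3$ be a compact region. Its Blum medial axis is the set of centers of the maximal balls contained in $\Omega$ \cite{BN}. When the boundary is smooth and generic, this set has finitely many local models, found by Yomdin \cite{Y} and Mather \cite{M}. Damon \cite{D} took it as the measure of the geometric complexity of $\Omega$, and showed how it is built from sheets attached to a network of $Y$--branch curves. The vertices of the network are the $6$--junction points, the centers of balls with four points of tangency. His formulas fix a signed sum of the numbers of the various pieces in terms of the topology of $\Omega$. They put no upper bound on the number of vertices. Our goal is to bound this number by the size of a description of the boundary.

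In the plane there is no difficulty. The medial axis of a polygon with $n$ sides is a planar graph, and Euler's formula shows that it has $O(n)$ vertices. In $\R^3$ the corresponding question is a long-standing problem, usually stated for the Euclidean Voronoi diagram of $n$ lines, segments or triangles \cite[Problem 3]{MO}. Simple examples have on the order of $n^2$ vertices (see also Aronov \cite{Ar}), and a nearly quadratic upper bound is conjectured. The general upper bound is $O(n^{3+\eps})$, from Sharir's theorem on lower envelopes \cite{S}.

Nearly quadratic bounds are known in several neighboring situations. They hold when the Euclidean ball is replaced by a fixed polytope, by Chew, Kedem, Sharir, Tagansky and Welzl \cite{CK} for lines and by Koltun and Sharir \cite{KS2} for polyhedra. They hold for a single level set of the distance to a polyhedron, by Agarwal and Sharir \cite{AS}. For the Euclidean diagram they hold for lines with a bounded number of directions \cite{KS1} and for lines in one ruling of a quadric \cite{PH}. Rubin \cite{R} obtained such a bound for the related problem of points moving in the plane at unit speed. For the Euclidean medial axis of a polyhedron we know of no published bound with exponent below $3$, even when the coordinates are small integers.

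\subsection*{The bound for general regions}
We prove that a polyhedron with $n$ triangles, whose vertices have integer coordinates of $L$ bits, has a medial axis with
\[
O(n^{2+\eps}L^{C})
\]
vertices, where $\eps>0$ is arbitrary and $C$ depends only on $\eps$ (Corollary~\ref{poly}). Thus the conjectured exponent is correct whenever $L=n^{o(1)}$. No general position is assumed.

This follows from Theorem~\ref{main}, which applies to any $n$ disjoint semialgebraic sets of bounded complexity. There $L$ is replaced by the logarithm of a ratio of lengths, and the balls which are counted must have a fixed \emph{margin}, which in particular keeps their centers away from focal points. The margin is automatic for convex sets. Corollary~\ref{patch} gives the resulting bound for regions with curved boundary. We do not remove the dependence on $L$, so the conjecture for arbitrary real coordinates is not settled here.

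The proof has two levels. At the first we fix a pair of boundary patches and look at the junction points on the sheets which separate them. Apart from a few exceptions, each such point has companions at many different scales. The points can be grouped into a small number of clusters, which we call anchors, that record this.

At the second level we consider all the pairs which share an anchor and have their companions in the same places. These pairs form a sparse graph. The reason is that the diagram of a bounded number of patches is a product at all but a bounded number of scales, by Hardt's triviality theorem \cite{H}. The radial segments from the medial axis to the boundary then project to disjoint paths in a square. Finally, a junction point can be recovered from one pair, one of its anchors, and two steps in these sparse graphs. This gives the count.

The random sampling in Section~\ref{S7} follows Clarkson and Shor \cite{CS}. Counting complete subgraphs through an orientation of small out-degree goes back to Chiba and Nishizeki \cite{CN}. The idea of controlling the reappearances of a pair by bounded alternation underlies the theory of Davenport--Schinzel sequences \cite{SA} and Rubin's work.

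\section{Medial balls and their contact elements}\label{S1}

\subsection*{Sites, margin and spread}
Fix an integer $k$ and a number $0<\eta\le1$. The \emph{sites} are $n$ pairwise disjoint nonempty compact semialgebraic subsets of $\R^3$, each described by at most $k$ real polynomials of degree at most $k$. The distance to the site $a$ is denoted by $d_a$.

\begin{Definition}
A \emph{medial ball} is a closed ball $B$ whose interior misses all the sites and which meets exactly three or exactly four of them. Let $x$ be its center and $r$ its radius. It has \emph{margin} $\eta$ if the following holds whenever $B$ meets a site $a$ at a point $p$: the ball of radius $(1+\eta)r$ which contains $B$ and is tangent to it at $p$ has interior disjoint from $a$.
\end{Definition}

Such a ball meets $a$ in a single point $p_a$. We put $\nu_a=(x-p_a)/r$ and call $e_a=(p_a,\nu_a)\in\R^6$ the \emph{contact element} and $[x,p_a]$ the \emph{radial segment}. A ball centered on this segment and passing through $p_a$ lies inside $B$. Hence every point of the radial segment other than $x$ is strictly closer to $a$ than to any other site. If all sites are convex, every medial ball has margin $1$.

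A finite family of medial balls has \emph{spread} at most $\Delta\ge2$ if, for some $\lambda>0$, all its centers and contact points lie in a set of diameter $\Delta\lambda$, any two centers are at least $\lambda$ apart, and any two contact points of the same ball are at least $\lambda$ apart.

\subsection*{Estimates for balls of nearly equal radius}
Outside Sections~\ref{S4} and~\ref{S5}, $\cV$ is a finite family of medial balls with margin $\eta$, spread at most $\Delta$, and radii in $[1,1+\eta/10]$. Its centers and contact points then lie in a set of diameter $3\Delta$, and the distances just mentioned are at least $1/\Delta$. We also fix $0<\eps<1$. The sign $\lesssim$ hides a constant depending only on $\eta$. Constants in $O(\cdot)$ may depend on $k$ and $\eps$ as well.

Let $B,B'\in\cV$ have centers $x,x'$ and radii $r,r'$, and let $(p,\nu)$ and $(p',\nu')$ be contact elements of $B$ and $B'$, on any sites. Adding the inequalities $|x-p|^2\le|x-p'|^2$ and $|x'-p'|^2\le|x'-p|^2$ gives
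\begin{equation}\label{mono}
(x'-x)\cdot(p'-p)\ge0 .
\end{equation}
Taken separately, they say that $2r(p'-p)\cdot\nu\le|p'-p|^2$ and $2r'(p-p')\cdot\nu'\le|p'-p|^2$. Therefore
\begin{equation}\label{flat}
|(p'-p)\cdot\nu|\lesssim|p'-p|\,\bigl(|p'-p|+|\nu'-\nu|\bigr).
\end{equation}
We shall also use the identity
\begin{equation}\label{diff}
x'-x=(p'-p)+r'(\nu'-\nu)+(r'-r)\nu .
\end{equation}

The next lemma is a form of Federer's estimate for sets of positive reach \cite{F}.

\begin{Lemma}\label{lip}
Suppose $p$ and $p'$ lie on the same site, and write $x'=p+h\nu+w$ with $w\perp\nu$. If $\frac12\le h\le(1+\eta/2)r$, then $|p'-p|+|\nu'-\nu|\lesssim|w|$.
\end{Lemma}
\begin{proof}
Put $q=p'-p$ and $R=(1+\eta)r$. The margin gives $2R\,q\cdot\nu\le|q|^2$. Since $|x'-p'|\le|x'-p|$,
\[
|q|^2\le2q\cdot(h\nu+w)\le(h/R)|q|^2+2|q||w| .
\]
As $h/R\le1-\eta/4$, we get $|q|\le8|w|/\eta$. The bound on $\nu'-\nu$ follows from $r'\nu'=h\nu+w-q$.
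\end{proof}

\begin{Lemma}\label{block}
Suppose $|p'-p|+|\nu'-\nu|\le\rho\le\theta$. Suppose that $B$ has another contact normal at distance in $[\theta,2\theta)$ from $\nu$, and $B'$ has one at distance in $[\theta,2\theta)$ from $\nu'$. Then $|r'-r|\lesssim\rho/\theta$.
\end{Lemma}
\begin{proof}
By symmetry assume $r'\ge r$. Let $q$ be the other contact point of $B$ and put $\ell=|q-p|$, so that $\theta\le\ell\le3\theta$. We have
\[
2r(q-p)\cdot\nu=\ell^2,\qquad 2r'(q-p')\cdot\nu'\le|q-p'|^2 .
\]
By \eqref{flat}, replacing $(p',\nu')$ by $(p,\nu)$ changes each side of the inequality by an amount $\lesssim\theta\rho$. Thus $(r'/r-1)\ell^2\lesssim\theta\rho$.
\end{proof}

\section{Tree structure for pairs of sites}\label{S2}

We shall use constants $\delta,\kappa,\Lambda,m,M,N$, chosen in this order. The first two are small and the others large. Only $m$, $M$ and $N$ depend on $k$ and $\eps$, and none depends on $n$ or $\Delta$. A \emph{scale} is an integer power of $2$, and $\delta$ is a scale. Dyadic cubes are half-open.

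\subsection*{Flags and nodes}
Order the sites. A \emph{flag} is a triple $(B,a,b)$, where $B\in\cV$ touches the sites $a<b$. Its \emph{type} is the scale $\theta$ with $\theta\le|\nu_a-\nu_b|<2\theta$. We have $\theta\le2$, and there are $O(\log\Delta)$ types. To the flag we attach the point $z=(e_a,e_b)\in\R^{12}$. Note that $|e_a-e_b|\lesssim\theta$.

When $\theta$ is small the two radial segments are nearly parallel, and distances along them must be discounted. Let $Q$ be a dyadic cube of side $\delta\theta$ which contains $z$ for some flag of type $\theta$. Choose one such flag and let $v$ be its normal $\nu_a$. Let $A=A_Q$ be the linear map which multiplies $v$ by $\theta$ and fixes the vectors orthogonal to $v$. For every flag of type $\theta$ with $z\in Q$, and for $\nu=\nu_a$ or $\nu_b$,
\begin{equation}\label{Anu}
|\nu-v|\le3\theta,\qquad\theta/2\le|A\nu|\le4\theta .
\end{equation}
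For any vector $D$, the component orthogonal to $v$ has length at most $|AD|$, and $|D\cdot v|\le|AD|/\theta$.

\begin{Definition}
Let $f$ be a flag of type $\theta$ and $\rho$ a scale. If $\rho\ge\delta\theta$, the \emph{node} of $f$ of scale $\rho$ consists of the flags of type $\theta$ whose points $z$ lie in the same dyadic cube of side $\rho$ as that of $f$. If $\rho<\delta\theta$, it consists of the flags of type $\theta$ with the same cube $Q$ as $f$, whose points $A_Qx$ lie in the same dyadic cube of side $\rho$ as that of $f$.
\end{Definition}

A node is always taken together with its type and scale. It determines the nodes of all larger scales which contain it. The next lemma lets us pass between nodes of different types.

\begin{Lemma}\label{transfer}
Let $a$ be a site.
\begin{enumerate}
\item For the flags which involve $a$ and lie in a given node of scale $\rho$, the contact elements $e_a$ lie in $O(1)$ dyadic cubes of side $\rho$.
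\item The flags of type $\theta$ which involve $a$, and have $e_a$ in a given cube of side $\rho$, lie in $O(1)$ nodes of scale $\rho$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $\rho\ge\delta\theta$ both statements hold because the two contact elements of a flag differ by $O(\rho)$. Let $\rho<\delta\theta$.

For (1), let $D$ be the difference of the centers of two such flags. Then $|AD|\lesssim\rho$, so $|D|\lesssim\rho/\theta\le\delta$. By \eqref{Anu}, the component of $D$ orthogonal to the normal $\nu_a$ of the first flag is $\lesssim\rho$. For small $\delta$, Lemma~\ref{lip} applies and gives the claim.

For (2), there are $O(1)$ possibilities for $Q$. For two flags with the same $Q$, Lemma~\ref{block} gives $|r'-r|\lesssim\rho/\theta$. Then \eqref{diff} and \eqref{Anu} give $|A(x'-x)|\lesssim\rho$.
\end{proof}

\subsection*{Occupied scales}
Let $f$ be a flag of type $\theta$. A \emph{companion of $f$ at the scale $t$} is a flag $f'$ with the same two sites and the same type, such that
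\begin{itemize}
\item if $t\ge\delta\theta$, then $t\le|z'-z|<2t$;
\item if $t<\delta\theta$, then $f'$ has the same cube $Q$ as $f$, and $t\le|A_Q(x'-x)|<2t$.
\end{itemize}
If there is such a companion, $t$ is \emph{occupied} for $f$. All occupied scales lie between constant multiples of $\Delta^{-2}$ and $\Delta$, so only $O(\log\Delta)$ scales occur.

\begin{Lemma}\label{cover}
Fix two sites, a type $\theta$ and a scale $\rho$. The flags with these sites and this type which have at most $N$ occupied scales $t\ge\rho$ lie in $O(1)$ nodes of scale $\rho$.
\end{Lemma}
\begin{proof}
Let $P\subset\R^d$ be finite. Suppose that for each point of $P$ there are at most $N$ scales $t\ge\rho$ for which another point of $P$ is at a distance in $[t,2t)$. We claim that $P$ meets at most $C_d^{N+1}$ dyadic cubes of side $\rho$. This is clear if the diameter $\Phi$ of $P$ is less than $4\rho$. Otherwise each point has another at distance at least $\Phi/2$, and so has such a scale $t>\Phi/4$. Divide $P$ into at most $C_d$ parts of diameter at most $\Phi/4$. Each part satisfies the hypothesis with $N-1$ in place of $N$, and the claim follows by induction.

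Apply the claim to the points $z$, at the scale $\max(\rho,\delta\theta)$. If $\rho<\delta\theta$, apply it again to the points $A_Qx$, for each of the $O(1)$ cubes $Q$ obtained. By \eqref{diff} and \eqref{Anu} these points form a set of diameter $\lesssim\theta$, so the scales $t\ge\delta\theta$ increase $N$ by only $O(1)$.
\end{proof}

\subsection*{Anchors}
Call a flag \emph{exceptional} if it has fewer than $N$ occupied scales. A node of sufficiently small scale contains at most one flag with two given sites. So by Lemma~\ref{cover},
\begin{equation}\label{exc}
\text{there are $O(n^2\log\Delta)$ exceptional flags.}
\end{equation}
We take $\Lambda>1/\delta$ and distinguish three \emph{ranges} of scales:
\[
\text{I:}\ \ t\le\theta/\Lambda,\qquad
\text{II:}\ \ \Lambda\theta\le t\le1/\Lambda,\qquad
\text{III:}\ \ t\ge\Lambda .
\]
Only $O(\log\Lambda)$ scales belong to none of them. Let $N$ be large in terms of $M$ and $\Lambda$. Then for each nonexceptional flag $f$ we can choose, among its $N$ largest occupied scales, a sequence
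\[
t_0<t_1<\dots<t_M,\qquad t_{j}\ge\Lambda t_{j-1},
\]
which lies in a single range. We fix such a sequence, and a companion $f_j$ at each scale $t_j$. The node of $f$ of scale $t_0$ is the \emph{anchor} of $f$. By Lemma~\ref{cover}, applied to each type and each value of $t_0$,
\begin{equation}\label{anch}
\text{the flags with two given sites have $O(\log^2\Delta)$ anchors.}
\end{equation}

\section{Graphs associated to anchors}\label{S3}

\subsection*{Coordinates at each level}
The type and scale of an anchor determine its range. In each anchor we fix a reference flag, with center $x_0$ and first contact element $(p_0,\nu_0)$. We define affine coordinates $y$ on $\R^3$, a group of dilations $g_t$, $t>0$, and a linear map $W$ as follows.
\begin{itemize}
\item In range I, $y=A_Q(x-x_0)$ and $W(y)=y$.
\item In range II, $y=(y_1,y_2,y_3)$ are orthonormal coordinates with origin $p_0$ and third axis along $\nu_0$, and $W(y)=(y_1,y_2,0)$.
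\item In range III, $y=x-x_0$ and $W(y)=y$.
\end{itemize}
In all cases $g_t(y)=y+(t-1)W(y)$. For a flag $f$ with this anchor and $1\le j\le M$, the \emph{coordinates of level $j$} are $u=g_{t_j}^{-1}(y)$.

\begin{Lemma}\label{position}
There is $c>0$, depending only on $\eta$, with the following property for small $\delta$ and large $\Lambda$. Use the coordinates of level $j$, and let $u_j$ be the center of the companion $f_j$. Then $|u_j|\le1/c$ and $|W(u_j)|\ge c$. Moreover:
\begin{enumerate}
\item In ranges I and II, the radial segments of $f_j$ to its two sites have length at least $c$, and make an angle at least $c$ with the line spanned by $W(u_j)$.
\item In range III, these segments have length at most $2/\Lambda$.
\end{enumerate}
\end{Lemma}

The proof is given in Section~\ref{S6}.

\subsection*{Patterns}
Let $u_j^*$ be a point of the lattice $\kappa^2\mathbb Z^3$ nearest to $u_j$. By Lemma~\ref{position} it belongs to a finite set which depends only on $\kappa$ and $\eta$. The \emph{pattern} of $f$ is the list
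\[
(t_1,\dots,t_M,\ u_1^*,\dots,u_M^*).
\]
There are $O(\log^M\Delta)$ patterns. To an anchor and a pattern we associate a graph. Its vertices are the sites, and $\{a,b\}$ is an edge if some flag with the sites $a,b$ has this anchor and this pattern.

\begin{Proposition}\label{sparse}
For a suitable choice of the constants, every subgraph with $K$ vertices of one of these graphs has $O(K^{1+\eps})$ edges.
\end{Proposition}

This is proved in Section~\ref{S7}. By repeatedly removing a vertex of least degree, we can therefore orient each of the graphs so that all out-degrees are $O(n^\eps)$. We fix these orientations.

\section{General bound}\label{S4}

\begin{Thm}[General bound]\label{main}
For every $k$, $0<\eta\le1$ and $\eps>0$ there is a constant $C$ with the following property. Take $n$ pairwise disjoint compact semialgebraic sets in $\R^3$, each described by at most $k$ polynomials of degree at most $k$. Let $\cV$ be a finite family of medial balls with margin $\eta$ and spread at most $\Delta$, no two of which touch the same set of sites. Then
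\[
|\cV|\le C\,n^{2+\eps}(\log 2\Delta)^{C}.
\]
\end{Thm}
\begin{proof}
The ratio of any two radii is at most $2\Delta$. After dividing $\cV$ into $O(\log\Delta)$ families and rescaling each, we may assume that the radii lie in $[1,1+\eta/10]$. By \eqref{exc} we need only count the balls with no exceptional flag.

Let $B$ be such a ball. Each pair of its sites is an edge of the graph given by the anchor and pattern of the corresponding flag, and so has an orientation. The sites of $B$ thus form a tournament. Let $T$ be its initial strong component. Then $T$ is strongly connected, and each site of $T$ points to each site outside $T$. Among the flags of $B$ which involve a site of $T$, choose one whose anchor has the least scale, and call this scale $\rho$.

We recover the sites of $B$ by a sequence of choices. Along with each site we record the dyadic cube of side $\rho$ which contains its contact element.

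First choose the two sites of the selected flag and its anchor. By \eqref{anch} there are $O(n^2\log^2\Delta)$ possibilities. This fixes $\rho$, and by Lemma~\ref{transfer}(1) there are $O(1)$ possibilities for the two cubes.

Suppose some site of $B$ is still unknown. At least one site of $T$ is known, so the tournament has an edge from a known site $a\in T$ to an unknown site $b$. The flag of this edge has an anchor of scale $t_0\ge\rho$. Choose $a$, the type of the flag, the scale $t_0$, and the pattern. There are $O(\log^{M+2}\Delta)$ possibilities. By Lemma~\ref{transfer}(2) there are then $O(1)$ possibilities for the node of scale $\rho$ of the flag, and this node determines the anchor. Now the oriented graph is known, and $b$ is one of the $O(n^\eps)$ out-neighbors of $a$ in it. Finally, Lemma~\ref{transfer}(1), applied to the node of scale $\rho$, leaves $O(1)$ possibilities for the cube containing $e_b$.

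After at most two such steps all sites of $B$ are known, and they determine $B$. So the number of these balls is $O(n^{2+2\eps}\log^{2M+6}\Delta)$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{Example}[Sharpness]
Place $l$ equally spaced points on each of two skew lines. The sphere through two consecutive points of each line has no other point inside or on it. This gives $(l-1)^2$ medial balls for $2l$ point sites, with spread polynomial in $l$. So the exponent $2$ cannot be lowered. Replacing the points by small tetrahedral cavities in a large cube gives polyhedra with the same behavior and with coordinates of $O(\log l)$ bits.
\end{Example}

\section{Bounds for curved and polyhedral regions}\label{S5}

Suppose the boundary of the compact region $\Omega$ is the disjoint union of $n$ semialgebraic submanifolds of dimensions $0$, $1$ and $2$, called \emph{patches}. A \emph{junction point} is a point of $\Omega$ which has exactly four nearest boundary points, these being not coplanar. For generic smooth boundaries these are the $6$--junction points. A junction point has margin $\eta$ if its ball satisfies the margin condition for the patches which contain the four points.

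\begin{Corollary}\label{patch}
Suppose each patch is described by at most $k$ polynomials of degree at most $k$, with integer coefficients of at most $L\ge2$ bits. Then the number of junction points with margin $\eta$ is at most $Cn^{2+\eps}L^{C}$, where $C=C(k,\eta,\eps)$.
\end{Corollary}
\begin{proof}
Let $x$ be such a point. Because of the margin, its four nearest points lie in four different patches, and each is the unique nearest point of the closure of its patch. The four distance functions are therefore differentiable at $x$, and their gradients $\nu_a$ are affinely independent. So $x$ is an isolated point of the set where the four distances are equal. This set has bounded complexity. Hence each quadruple of patches gives $O(1)$ points $x$, and we may keep one for each quadruple.

By quantifier elimination with bounds on bit size \cite[Chapter 14]{BPR}, the coordinates of $x$ and of its contact points are roots of nonzero integer polynomials of bounded degree with coefficients of $O(L)$ bits. The same holds for the difference of two such numbers. A nonzero root of such a polynomial has absolute value between $2^{-O(L)}$ and $2^{O(L)}$. So the balls have spread $2^{O(L)}$.

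From each patch $a$ remove the points at distance less than $\sigma$ from $\bar a\setminus a$. For small $\sigma>0$ the remaining sets contain all the contact points. They are compact, disjoint and of bounded complexity, and Theorem~\ref{main} applies to those which are nonempty.
\end{proof}

If each patch is convex as seen from $\Omega$, in the sense that it lies behind the tangent plane of every inscribed ball touching it, then all junction points have margin $1$. For flat patches we can also count the degenerate vertices.

\begin{Corollary}[Bound for polyhedra]\label{poly}
Let $\Gamma\subset\R^3$ be a simplicial complex of dimension at most $2$ with $n$ simplices, whose vertices have integer coordinates of at most $L\ge2$ bits. The number of points of $\R^3$ whose nearest points on $\Gamma$ are not coplanar is at most $Cn^{2+\eps}L^C$, where $C=C(\eps)$. In particular, this bounds the number of vertices of the medial axis of a polyhedron with boundary $\Gamma$.
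\end{Corollary}
\begin{proof}
Use the open simplices as patches. Each of the points $x$ in question has at most one nearest point in each patch, and four of its nearest points are not coplanar. As in the preceding proof, there are finitely many such $x$, and their balls have spread $2^{O(L)}$. Shrink the open simplices to disjoint compact convex sets containing all the contact points. Then replace each set $a$ by its closed $c_a$--neighborhood, with $c_a>0$ small. Outside the new sites the distance functions are $d_a-c_a$, and they are $C^1$. A Lipschitz image of $\R^3$ in $\R^4$ has measure zero, so for generic $c_a$ no five of these functions agree at any point.

Fix $x$, and let the $\nu_a$ be its contact normals. Choose $\xi$ in the interior of their convex hull and on no plane through three of them. The function $\min_a d_a(y)-\xi\cdot y$ has a strict local maximum at $x$. For small $c_a$, the function $\min_a(d_a(y)-c_a)-\xi\cdot y$ then has a local maximum at a point $x'$ near $x$. There $\xi$ is a convex combination of the gradients of the functions attaining the minimum. By the choice of $\xi$ there are at least four of these, hence exactly four, and they are affinely independent.

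So $x'$ is the center of a medial ball with margin $1$, and each quadruple of sites gives $O(1)$ such points. These balls and their contact points are as close as we please to the original ones, so the spread is still $2^{O(L)}$. Apply Theorem~\ref{main}.
\end{proof}

\begin{Example}[Knot complement regions]
Let $\Gamma$ consist of a polygonal knot or link together with the surface of a box containing it. Removing a thin tubular neighborhood of the link from the box gives a polygonal version of the knot complement regions of \cite[Example 2.7]{D}. Its vertices are found among the points counted in Corollary~\ref{poly}, once the box is moved outward by the radius of the tube. So a link with $n$ sticks and coordinates of $O(\log n)$ bits gives $O(n^{2+\eps})$ junction points.
\end{Example}

\section{Radial segments and product structures}\label{S6}

We return to the setting of Section~\ref{S3}.

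\begin{proof}[Proof of Lemma~\ref{position}]
Let $B$ be the ball of $f$ and $B'$ that of $f_j$, and mark the data of $B'$ with primes. The reference flag lies in the same node of scale $t_0\le t_j/\Lambda$ as $f$.

\emph{Range I.} Put $D=x'-x$. Then $t_j\le|AD|<2t_j$, and $u_j$ differs from $AD/t_j$ by an amount $\lesssim1/\Lambda$. This gives the bounds on $u_j$. By \eqref{Anu} the radial segments have length at least $\theta/(2t_j)\ge\Lambda/2$.

For the angles, note that for any vectors $D$ and $w$,
\begin{equation}\label{dual}
|D\cdot w|\le|AD|\,\bigl(|w|+|w\cdot v|/\theta\bigr).
\end{equation}
Let $w$ be $p_a'-p_a$ or $p_b'-p_b$. Since $f$ and $f_j$ have the same cube $Q$, we have $|w|\lesssim\delta\theta$, and \eqref{flat} and \eqref{Anu} give $|w\cdot v|\lesssim\delta\theta^2$. So $|D\cdot w|\lesssim\delta\theta|AD|$. By \eqref{mono}, both $D\cdot(p_a'-p_b)$ and $D\cdot(p_b'-p_a)$ are nonnegative. As $p_b'-p_a'=r'(\nu_a'-\nu_b')$, it follows that
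\[
|D\cdot(\nu_a'-\nu_b')|\lesssim\delta\theta\,|AD| .
\]
Define the linear form $\varphi(Y)=A^{-1}Y\cdot(\nu_a'-\nu_b')/\theta$. We have
\[
\nu_a'\cdot(\nu_a'-\nu_b')=-\nu_b'\cdot(\nu_a'-\nu_b')=\tfrac12|\nu_a'-\nu_b'|^2 .
\]
Hence $|v\cdot(\nu_a'-\nu_b')|\lesssim\theta^2$, and by \eqref{dual} the norm of $\varphi$ is $\lesssim1$. The same identity and \eqref{Anu} give $|\varphi(A\nu)|\ge\theta/2\ge|A\nu|/8$ for $\nu=\nu_a'$ and $\nu=\nu_b'$. On the other hand, $|\varphi(AD)|\lesssim\delta|AD|$. For small $\delta$, the angle between $A\nu$ and the line spanned by $AD$ is therefore bounded below. For large $\Lambda$ the same holds with $u_j$ in place of $AD$.

\emph{Range II.} Here $\theta\le t_j/\Lambda$, so $t_j/2\le|e_a'-e_a|<2t_j$. Write $x'=p_a+h\nu_a+w$ with $w\perp\nu_a$. Then $|w|\lesssim t_j$ and $|h-r'|\lesssim t_j\le1/\Lambda$. Lemma~\ref{lip} applies and gives $|w|\gtrsim t_j$. The distance from $x'$ to the third coordinate axis differs from $|w|$ by an amount $\lesssim t_0$. This gives the bounds on $u_j$. The normals $\nu_a'$ and $\nu_b'$ differ from $\nu_0$ by an amount $\lesssim t_j$. So in the coordinates of level $j$, each radial segment has third component of size at least $\frac12$ and first two components of size $\lesssim1$. Since $W(u_j)$ has third component $0$, (1) follows.

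\emph{Range III.} The normals are unit vectors, and the contact points are within distance $2$ of the centers. Hence $|x'-x|$ and $|x'-x_0|$ are comparable to $t_j\ge\Lambda$, and the radial segments have length at most $2/t_j$.
\end{proof}

\subsection*{Cones and paths}
Fix an anchor and a pattern, and let $G$ be their graph. For each edge $e$ of $G$ fix one flag which gives rise to it. Let $B_j(e)$ be the ball of its companion at the scale $t_j$.

For a lattice point $u^*$ occurring in a pattern, fix a closed square $\Sigma(u^*)$ of side $2\kappa$, centered at $u^*$ and orthogonal to $W(u^*)$. The squares $g_t\Sigma(u^*)$, $t>0$, are disjoint, since the linear function $y\cdot W(u^*)/|W(u^*)|^2$ takes the value $t$ on $g_t\Sigma(u^*)$. In the coordinates $y$, put
\[
\Sigma_j=g_{t_j}\Sigma(u_j^*),\qquad Z_j=\bigcup_{t_j/2\le t\le2t_j}g_t\Sigma(u_j^*).
\]
The \emph{lateral faces} of $Z_j$ are the four faces swept out by the sides of the square. Choose $\kappa$ small in terms of $c$, and take $\Lambda\ge\kappa^{-2}$.

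In the coordinates of level $j$, the set $Z_j$ contains a ball about $u_j^*$ of radius $\gtrsim\kappa$. It lies within distance $3\kappa$ of the line through $u_j^*$ in the direction $W(u_j^*)$. The center of $B_j(e)$ is within $\kappa^2$ of $u_j^*$, so it is interior to $Z_j$. We now use Lemma~\ref{position} to define a path $\gamma_j(e)\subset Z_j$ for each edge $e=\{a,b\}$.

In ranges I and II, the radial segments of $B_j(e)$ to $a$ and to $b$ leave $Z_j$ after a length $\lesssim\kappa$. This is before they end, and before the parameter $t/t_j$ can reach $\frac12$ or $2$. So they leave through lateral faces. We let $\gamma_j(e)$ be the union of the two segments up to their first points on the boundary of $Z_j$. In range III both segments lie in $Z_j$, and $\gamma_j(e)$ is their union.

\subsection*{Regular levels}
Call the level $j$ \emph{regular} for a set $S$ of sites if there is a homeomorphism $Z_j\to\Sigma_j\times[t_j/2,2t_j]$ with two properties. It sends $y\in\Sigma_j$ to $(y,t_j)$. It also carries each lateral face, and each set $Z_j\cap\{d_a<d_b\}$ with $a,b\in S$, to the product of a subset of $\Sigma_j$ with the interval. We write $\pi\colon Z_j\to\Sigma_j$ for its first component. Thus $y$ and $\pi(y)$ are joined by a path along which the comparisons among the $d_a$, $a\in S$, and membership in the lateral faces do not change. A level which is regular for $S$ is regular for its subsets.

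\begin{Lemma}\label{regular}
For each $l$ there is a number $\mu(l)$, independent of $M$, such that for any set of at most $l$ sites all but $\mu(l)$ levels are regular.
\end{Lemma}
\begin{proof}
We use Hardt's theorem \cite{H}, \cite[Section 9.3]{BCR}. Given a continuous semialgebraic function on a semialgebraic set, and finitely many semialgebraic subsets, it provides a finite set of values outside which the function is a trivial fibration over each interval, compatibly with the subsets. The number of these values is bounded in terms of the complexity of the data.

Apply this to the function $t$ on $\bigcup_{t>0}g_t\Sigma(u^*)$, for each of the possible lattice points $u^*$. The number of lattice points does not depend on $M$, so neither does the total number of values obtained. The intervals $[t_j/2,2t_j]$ are disjoint, and $j$ is regular whenever its interval contains none of these values.
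\end{proof}

Say that an edge $e$ \emph{avoids} an edge $e'$ if they have no common vertex and none of the balls $B_j(e)$ touches both ends of $e'$. A ball touches at most four sites. So among the edges disjoint from $e$, at most $M$ are not avoided by $e$.

\begin{Lemma}\label{disjoint}
If $e$ avoids $e'$, and $j$ is regular for a set containing the ends of both, then $\pi(\gamma_j(e))$ and $\pi(\gamma_j(e'))$ are disjoint.
\end{Lemma}
\begin{proof}
Let $e=\{a,b\}$ and $e'=\{a',b'\}$. At a point of $Z_j$, consider the set of those among these four sites which are nearest. This set is preserved by $\pi$. On $\gamma_j(e)$ it is $\{a\}$, or $\{b\}$, or a set containing $a$ and $b$ but not both $a'$ and $b'$. On $\gamma_j(e')$ it is $\{a'\}$, or $\{b'\}$, or a set containing $a'$ and $b'$.
\end{proof}

\section{Sparseness of the graphs}\label{S7}

We now prove Proposition~\ref{sparse}. Let $H$ be a subgraph of $G$ with $K$ vertices and $E$ edges.

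\subsection*{Range III}
We use the theorem of Kostochka and Pyber \cite{KP}: a graph with $K$ vertices and at least $4^{25}K^{1+\eps}$ edges contains a subdivision of $K_5$ with $O(1/\eps)$ vertices. We also use the Hanani--Tutte theorem \cite{T}, in the form that a graph is planar if it can be drawn in the plane so that edges with no common vertex are disjoint.

We thin out $H$ three times, each time keeping a constant fraction of its edges. First, by a random division of the vertices into two classes, we arrange that every edge $\{a,b\}$, $a<b$, has $a$ in the first class and $b$ in the second. Second, each set $a\cap Z_j$ has $O(1)$ components, which we number. For each edge and each $j$, record the numbers of the components which contain the two ends of $\gamma_j(e)$, and keep the edges with the most frequent record. Then for each vertex $a$ and each $j$, all the paths ending on $a$ end in one component $C_{a,j}$ of $a\cap Z_j$. Third, a directed graph with out-degrees at most $M$ can be colored with $2M+1$ colors, so we can arrange that each edge avoids every edge disjoint from it.

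Suppose the remaining graph contains a subdivision of $K_5$ with $O(1/\eps)$ vertices. If $M$ is large, some level $j$ is regular for its vertex set. Place each vertex $a$ at a point of $\pi(C_{a,j})$. Draw each edge as $\pi(\gamma_j(e))$, prolonged within $\pi(C_{a,j})$ and $\pi(C_{b,j})$. The sites are disjoint, so on $C_{a,j}$ the site $a$ is strictly nearest. Hence the proof of Lemma~\ref{disjoint} also applies to the prolonged paths, and edges with no common vertex are disjoint. This is impossible for a subdivision of $K_5$. Therefore $E=O(K^{1+\eps})$.

\subsection*{Ranges I and II}
Let $F(K)$ be the greatest number of edges of a subgraph of $G$ with at most $K$ vertices. We shall show that there are $C_0$, depending only on $k$, and $C_1$, depending also on $m$ and $M$, such that
\begin{equation}\label{rec}
F(K)\le\max\Bigl\{C_1K,\ 6X\,F\bigl(2C_0K\tfrac{\log m}{m}\bigr)\Bigr\},\qquad X=\lceil C_0m\log m\rceil .
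\end{equation}
Take $m$ so large that $2C_0\frac{\log m}m\le\frac12$ and $6X\bigl(2C_0\frac{\log m}m\bigr)^{1+\eps}\le1$. Then \eqref{rec} gives $F(K)\le C_1K^{1+\eps}$ by induction. To prove \eqref{rec}, assume that $E>C_1K$. Choose a level $j$ uniformly at random, and independently a sample $R$ of $m$ independent uniformly distributed vertices of $H$.

\emph{Arcs and conflict lists.} Along a side of $\Sigma_j$, the sign of $d_a-d_b$ changes a bounded number of times for any two sites. Break ties by the order of the sites and disregard isolated points. The successive nearest members of $R$ then form a Davenport--Schinzel sequence of bounded order, whose length is $O(m\log m)$ \cite{SA}. So the boundary of $\Sigma_j$ is divided into at most $X$ closed arcs, on each of which one member of $R$ is nearest. Each endpoint is a corner, or a point near which the sign of some $d_a-d_b$, $a,b\in R$, is not constant.

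The \emph{conflict list} of an arc consists of the vertices of $H$ which are strictly nearer than this member of $R$ at some point of the arc. It contains no member of $R$. An arc and its list are determined, up to a bounded number of choices, by at most five members of the sample. Given these, a list with more than $C_0K\log m/m$ elements is missed by the rest of the sample with probability at most $m^{-C_0/2}$. There are $O(m^5)$ cases. So if $C_0$ is large, then with probability at least $\frac12$ every conflict list has at most $C_0K\log m/m$ elements.

By Lemma~\ref{regular}, the expected number of edges $e$ such that $j$ is not regular for $R\cup e$ is at most $E\mu(m+2)/M$. The expected number of ordered pairs $(e,e')$ such that $j$ is not regular for $R\cup e\cup e'$ is at most $E^2\mu(m+4)/M$. Take $M$ large in terms of $m$. By Markov's inequality we can fix $j$ and $R$ so that the conflict lists are small, there are at most $E/8$ such edges, and there are fewer than $E^2/(32X^4)$ such pairs. In particular $j$ is regular for $R$.

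\emph{Labels.} Let $y$ be a point of a lateral face of $Z_j$. Consider the points of $Z_j$ which lie in the same lateral faces as $y$ and give the same comparisons among the $d_a$, $a\in R$. Let $Y$ be the path component of $y$ in this set. By regularity, $Y\cap\Sigma_j$ is connected. It is thus a point, or an interval with no endpoint of an arc in its interior. Choose an arc $I(y)$ which contains it. Then $\pi(y)\in I(y)$ for the map $\pi$ associated to \emph{any} set $S\supset R$ for which $j$ is regular.

Call an edge $e=\{a,b\}$ \emph{good} if $a,b\notin R$ and $j$ is regular for $R\cup e$. At most $mK\le E/8$ edges meet $R$, so at least $3E/4$ edges are good. The \emph{label} of a good edge is the unordered pair of arcs $I(y_a),I(y_b)$, where $y_a$ and $y_b$ are the ends of $\gamma_j(e)$. At $y_a$ the site $a$ is strictly nearer than every member of $R$. The same is true at $\pi(y_a)$, so $a$ is in the conflict list of $I(y_a)$, and similarly for $b$. Hence the good edges with a given label lie in a subgraph with at most $2C_0K\log m/m$ vertices.

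\emph{Counting the labels.} Call a label \emph{heavy} if it is carried by at least $E/(4X^2)$ good edges. There are at most $X^2$ labels, so at least $E/2$ good edges have heavy labels.

We claim that two heavy labels cannot cross, that is, consist of four distinct arcs which alternate around the square. If they did, there would be at least $E^2/(16X^4)$ pairs $(e,e')$ with the first label on $e$ and the second on $e'$. The number of pairs in which $e$ does not avoid $e'$ is at most $E(2K+M)$, and this is less than $E^2/(32X^4)$ if $C_1$ is large. So for one of our pairs, $e$ avoids $e'$ and $j$ is regular for $R\cup e\cup e'$. By Lemma~\ref{disjoint}, $\pi(\gamma_j(e))$ and $\pi(\gamma_j(e'))$ are disjoint paths in the square $\Sigma_j$. But their ends alternate on its boundary, which is impossible.

A family of noncrossing pairs among $X$ cyclically ordered arcs has at most $3X$ members, including the pairs in which the two arcs are equal. Therefore
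\[
E/2\le3X\,F\bigl(2C_0K\log m/m\bigr).
\]
This proves \eqref{rec}, and completes the proofs of Proposition~\ref{sparse} and Theorem~\ref{main}. \qed

\section{Discussion and open questions}

Several questions are left open by the proof.
\begin{enumerate}
\item Can the power of $\log\Delta$ be removed from Theorem~\ref{main}? It arises only from the number of radii, types and scales that must be distinguished. Removing it would give the conjectured bound for polyhedra with arbitrary real coordinates.

\item Can the margin be removed? Theorem~\ref{main} uses it only through Lemma~\ref{lip}. Near a focal point the contact element moves much faster than the center, and Lemma~\ref{transfer}(1) fails. By contrast, the disjointness of the sites cannot be dropped, since $n$ planes in general position have on the order of $n^3$ medial balls.

\item The constant $C$ grows as $\eps\to0$, through the bound in Hardt's theorem. Is the true order for polyhedra $n^2$ times a slowly growing function?

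\item Damon \cite[Section 10]{D} asks which changes of the medial structure can be produced by deforming the region. How many transitions can occur along a deformation of $n$ patches which is algebraic of bounded degree in time?
\end{enumerate}

\end{document}
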